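# Non-Archimedean Analytic Torsion Classes and the Arithmetic Grothendieck-Riemann-Roch Theorem at All Places

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend to Berkovich spaces the theory of secondary classes on which the arithmetic Riemann-Roch theorem rests. Over any algebraically closed, complete, non-trivially valued non-archimedean field, we construct Chern forms and Bott-Chern classes of normed vector bundles of any rank, singular Bott-Chern classes for closed immersions, and analytic torsion classes in all degrees for projective morphisms of smooth varieties. The torsion classes are uniquely determined by transitivity and the Poincaré-Lelong formula. Their construction uses neither integral models nor resolution of singularities. When a local complete intersection model exists, the resulting Quillen norm recovers the determinant of its cohomology. We deduce an arithmetic Grothendieck-Riemann-Roch theorem over a field with an arbitrary family of places, in which archimedean and non-archimedean places are described in the same way.

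2020 Mathematics Subject Classification: 14G40, 14C40, 14G22, 32P05.

Keywords and Phrases: Arakelov geometry, Berkovich spaces, δ-forms, Bott-Chern classes, analytic torsion, arithmetic Riemann-Roch theorem.

## 0. Introduction

At an archimedean place, the arithmetic Riemann-Roch theorem [16], [18] depends on three constructions. Chern forms represent characteristic classes. Bott-Chern classes describe how these forms depend on the metric. Analytic torsion classes describe the failure of the Grothendieck-Riemann-Roch formula for forms. The last construction is due to Bismut, Gillet, Soulé, Köhler and Lebeau [1]–[4]. Burgos Gil and Liţcanu [8] put it on an axiomatic basis for closed immersions, and, with Freixas [6], [7], for all projective morphisms.

The finite places enter the same theorem through an integral model. An old goal of Arakelov geometry is to describe them by forms and currents too; see the introduction of [19]. Three approaches are relevant here.

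The first is due to Bloch, Gillet and Soulé [5]. They work over a discrete valuation ring, assume resolution of singularities, and define forms and currents as limits of Chow groups of special fibres. In that setting Gillet and Soulé [17] defined torsion currents and proved a Riemann-Roch theorem. This is the closest antecedent of the present paper. Dubocs [12] has recently studied Green currents of zero loci in the same framework.

The second approach is analytic. Chambert-Loir and Ducros [9] introduced forms and currents on Berkovich spaces. Gubler and Künnemann [19] enlarged the forms to δ-forms, and obtained first Chern forms and an intersection theory for divisors. Mihatsch [21] developed this theory further. These works treat line bundles and their intersections. They contain no Riemann-Roch theorem.

The third approach is the Deligne-Riemann-Roch isomorphism of Eriksson and Freixas [14]. It allows one to transport metrics to the determinant of the cohomology, which is the part of degree one of the problem.

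The purpose of this paper is to carry the analytic approach through to the Riemann-Roch theorem in all degrees. We now describe the results. Let $K$ be an algebraically closed field, complete for a non-trivial non-archimedean absolute value. A norm on a vector bundle will be locally of the form $\max_i e^{\varphi_i}|\ell_i|$, where the $\ell_i$ are linear forms and the $\varphi_i$ are piecewise linear functions.

**Claim 1** (theorem 1.5). *Normed vector bundles have canonical Chern δ-forms. The Whitney formula holds for the forms themselves, for every exact sequence with the induced norms.*

Let $f\colon X\to Y$ be a projective morphism of smooth varieties whose tangent bundles are normed. Let $\overline F$ be a normed vector bundle on $X$, and let $\overline G$ be a bounded complex of normed vector bundles with a quasi-isomorphism to $Rf_*F$. A torsion class is a δ-current $T$ on $Y^{\rm an}$, taken modulo the images of $d'$ and $d''$, such that
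$$d'd''T=[\operatorname{ch}(\overline G)\operatorname{Td}(\overline T_Y)]-f_*[\operatorname{ch}(\overline F)\operatorname{Td}(\overline T_X)].\tag{0.1}$$
Over $\mathbb C$ one can solve this equation with the $\partial\bar\partial$-lemma. Here we cannot appeal to such a lemma, so even the existence of one solution has to be proved.

**Claim 2** (theorem 4.3). *There is a unique theory of analytic torsion classes that is additive, satisfies the anomaly formulas, is transitive, and is given for divisors by the Poincaré-Lelong formula. It satisfies equation (0.1).*

If $Y$ is a point we obtain a norm on $\det R\Gamma(X,F)$, which we call the Quillen norm. We use the words "analytic torsion" in the axiomatic sense of [6]; no spectral definition is proposed. The following result identifies this norm in the presence of a model.

**Claim 3** (theorem 7.2). *For the data induced by a flat projective local complete intersection model $\mathcal X$ and a vector bundle $\mathcal F$ on it, the unit ball of the Quillen norm is $\det R\Gamma(\mathcal X,\mathcal F)$.*

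Finally let $k$ be an infinite field with any family of places, for instance a number field with all its places. We form arithmetic Chow groups from cycles over $k$ and one current at each place.

**Claim 4** (theorem 8.3). *For every projective morphism $f\colon X\to Y$ of smooth $k$-varieties,*
$$\widehat{\operatorname{ch}}(\overline G)\widehat{\operatorname{Td}}(\overline T_Y)=f_*\big(\widehat{\operatorname{ch}}(\overline F)\widehat{\operatorname{Td}}(\overline T_X)\big)+\mathrm a\big((T_v)_v\big).$$

The paper is arranged as follows. In section §1 we construct Chern forms. In section §2 we define Bott-Chern classes by transgression over $\mathbb P^1$, following [1]. Section §3 treats projective bundles and Koszul complexes. There the ultrametric inequality forces several integrals to vanish whose complex analogues do not.

In section §4 we state the main theorem and prove its uniqueness part, by means of a rigidity theorem that involves only divisors. Sections §5 to §7 prove the existence. We use the simple and the double deformation to the normal cone as in [2] and [8], and we combine immersions with projections as in [6], [10] and [22]. In section §8 the arithmetic Riemann-Roch theorem is derived from the rigidity theorem.

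## 1. Chern forms of normed vector bundles

In this section we recall the facts on δ-forms that we need, and we construct Chern forms in any rank.

**Notation 1.1.** Varieties are quasi-projective and integral, except that smooth varieties are only required to be equidimensional. Constructions are extended to cycles by linearity. The projective bundle $\mathbb P(E)$ parametrizes lines in $E$. Forms and currents on $X$ are the δ-forms and δ-currents on $X^{\rm an}$ of [19]. We write $dd^c=d'd''$, and $\widetilde D(X)$ for the sum of the spaces of currents of type $(p,p)$ modulo $\operatorname{Im}d'+\operatorname{Im}d''$.

A function is *piecewise linear* if it is locally obtained from functions $\log|f|$, with $f$ regular and invertible, by taking maxima and rational linear combinations. A metric on a line bundle is piecewise linear if $\log\|e\|$ is so for every local frame $e$.

We use the following results of Gubler and Künnemann [19].

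**A1** (§§4–7). Forms are a sheaf of bigraded differential algebras with inverse images. Currents are a module over it, with proper direct images. Forms of type $(p,p)$ with $p>\dim X$ vanish. A form $\beta$ of top degree is a signed Radon measure whose support meets no proper closed subvariety. If $b$ is proper and generically finite of degree $d$, then $b_*b^*\beta=d\beta$ as measures. For a form $\alpha$ and a rational section $s\neq0$ of a continuously metrized line bundle, integration defines a current $[\log\|s\|\,\alpha]$.

**A2** (§§7–9). A piecewise linear metric has a closed first Chern form $c_1(\overline L)$, which is additive and functorial. In a tropical chart it is the corner locus of $-\log\|e\|$. Moreover $dd^c[-\log\|s\|]=[c_1(\overline L)]-\delta_{\operatorname{div}s}$.

**A3** (§11). Let $s_1,s_2$ be rational sections of two such bundles, whose divisors have supports meeting in codimension at least two. Put $g_i=-\log\|s_i\|$. Then, in $\widetilde D(X)$,
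$$g_1\delta_{\operatorname{div}s_2}+[g_2\,c_1(\overline L_1)]=g_2\delta_{\operatorname{div}s_1}+[g_1\,c_1(\overline L_2)].$$

**A4** (§10). A top-degree product of first Chern forms of line bundles on a projective flat model is the associated Chambert-Loir measure. In particular it is carried by points that reduce to generic points of the special fibre.

**Remark 1.2.** Let $p\colon W\to X$ be proper. If $\alpha$ has type $(j,j)$ with $j<\dim W-\dim p(W)$, then $p_*[g\,\alpha\wedge p^*\beta]=0$, because the test forms involved vanish on $p(W)$. We then say that the current vanishes *by degree*. Also, an equality $p_*[\alpha]=[\alpha']$ gives an equality of measures for each test form. It therefore remains true after multiplication by a function $\log\|s\|$ on $X$.

**Definition 1.3.** A *norm* on a vector bundle $E$ is a family of norms on the fibres $E\otimes\mathscr H(x)$, $x\in X^{\rm an}$, that is locally of the form
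$$\|v\|=\max_i e^{\varphi_i}|\ell_i(v)|.$$
Here the $\ell_i$ are finitely many regular sections generating $E^\vee$, and the $\varphi_i$ are piecewise linear.

A norm on a line bundle is the same as a piecewise linear metric. Norms pass to inverse images and subbundles, and to direct sums by taking maxima. Every vector bundle embeds in a sum of very ample line bundles, so it has a norm. In the same way, a vector bundle on a projective model induces a norm.

**Lemma 1.4.** *Every flag in a fibre of a normed bundle has an adapted orthogonal basis. The induced norms on tensor products, exterior powers, duals and quotients are norms in the sense of definition 1.3, and they commute with inverse images.*

*Proof.* Let $S$ be a subspace of a fibre, and let $w$ generate $\det S$. Write $\ell_I=\bigwedge_{i\in I}\ell_i$ and $\varphi_I=\sum_{i\in I}\varphi_i$. Choose $I$ so that $e^{\varphi_I}|\ell_I(w)|$ is maximal. By Cramer's rule the norm of $S$ is $\max_{i\in I}e^{\varphi_i}|\ell_i|$. Hence $S$ has an orthogonal basis, and $\bigcap_{i\in I}\ker\ell_i$ is an orthogonal complement of $S$. This proves the first assertion.

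The norm of an exterior power is then $\max_Je^{\varphi_J}|\ell_J|$, and there is a similar formula for tensor products. Duals are obtained from $E^\vee=\bigwedge^{r-1}E\otimes(\det E)^{-1}$. If $S$ is a subbundle and $w$ is a local frame of $\det S$, the quotient norm is $\|w\wedge v\|/\|w\|$. All these expressions have the required form and commute with inverse images. $\square$

A short exact sequence of normed bundles is *strict* if its outer terms have the induced norms.

**Theorem 1.5.** *There is a unique way to attach to each normed vector bundle closed forms $c_i(\overline E)$ of type $(i,i)$, with $c=\sum c_i$ satisfying the following properties.*

1. *(Functoriality) $c(f^*\overline E)=f^*c(\overline E)$.*
2. *(Normalization) $c(\overline L)=1+c_1(\overline L)$ for a line bundle.*
3. *(Whitney formula) $c(\overline E)=c(\overline S)c(\overline Q)$ for every strict sequence $0\to\overline S\to\overline E\to\overline Q\to0$.*

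*The usual formulas for duals, tensor products and exterior powers hold for these forms.*

*Proof.* Locally $E$ has a complete flag. If $\overline L_1,\dots,\overline L_r$ are its graded pieces with the induced norms, we must have
$$c(\overline E)=\prod_i\big(1+c_1(\overline L_i)\big).\tag{1.6}$$
This proves the uniqueness. For the existence we have to show that (1.6) does not depend on the flag. The local forms then glue, and all the properties follow by choosing adapted flags and applying lemma 1.4.

Near a given point, any two flags are opposite to a third one. Two opposite flags come from one decomposition of $E$ into lines, so they are joined by a chain in which one member changes at each step. We may therefore assume that $E$ has rank two, with a frame $s_1,s_2$, and that the two flags are the lines $M_1,M_2$ generated by $s_1,s_2$. Both give $c_1=c_1(\det\overline E)$. The difference of the two expressions for $c_2$ is
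$$\omega\wedge dd^c\psi,\qquad \omega=c_1(\overline M_1)-c_1(\overline M_2),\qquad \psi=\log\frac{\|s_1\|\,\|s_2\|}{\|s_1\wedge s_2\|}\ge0,$$
where $dd^c\psi$ is the first Chern form of the trivial bundle with $\|1\|=e^{-\psi}$.

Suppose that $\psi(x)>0$. Then the distance from $s_2(x)$ to the line of $s_1(x)$ is less than $\|s_2(x)\|$. The values of regular functions are dense in $\mathscr H(x)$, so there is a regular function $a$ with $\|s_2-as_1\|<\|s_2\|$ at $x$, and hence near $x$. There $\|s_2\|=|a|\,\|s_1\|$. Thus $\omega$ vanishes on $\{\psi>0\}$.

The vanishing of a form is tested on the tropical varieties of charts of varieties mapping to $X$ [19, §4]. On such a chart, $\omega$ is a tropical cycle $C$, and the product $\omega\wedge dd^c\psi$ is the corner locus of $\psi$ on $C$. We have just seen that $\psi$ is zero on the support of $C$. So this corner locus is zero. $\square$

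A bounded complex of normed bundles is *strictly exact* at $x$ if its differential has norm at most $1$ at $x$, and its fibre at $x$ has a contracting homotopy of norm at most $1$. A complex that is strictly exact everywhere is spliced from strict short exact sequences.

## 2. Bott-Chern classes

Our next task is to describe the dependence of Chern forms on the norm. We arrange the resulting classes into torsors, which keep track of the anomaly formulas.

Let $\varphi$ be a power series with rational coefficients in the Chern classes of a finite family $E$ of vector bundles on $X$. Let $t$ be the coordinate of $\mathbb P^1$. Two choices of norms $\overline E_0,\overline E_\infty$ are joined by the norms
$$\|v\|=\max(\|v\|_0,|t|\,\|v\|_\infty)/\max(1,|t|)$$
on $X\times\mathbb P^1$, which we denote by $\overline E_t$. The *Bott-Chern class* is
$$\widetilde\varphi(\overline E_0,\overline E_\infty)=\mathrm{pr}_*[\log|t|\,\varphi(\overline E_t)]\in\widetilde D(X).\tag{2.1}$$
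By A2, its $dd^c$ is $[\varphi(\overline E_0)-\varphi(\overline E_\infty)]$. For a cycle $Z$, we write $\widetilde\varphi_Z$ for the direct image of the class formed on $Z$.

Let $t,u\colon W\to\mathbb P^1$ have divisors that meet properly, and let $\alpha$ be a closed form. Then A3 gives
$$\log|t|\,\alpha\,\delta_{\operatorname{div}u}=\log|u|\,\alpha\,\delta_{\operatorname{div}t}.\tag{2.2}$$

We give $\mathcal O(-\infty)\subset\mathcal O_{\mathbb P^1}$ the norm with $\|1\|=\max(1,|t|)$. It is trivialized isometrically by $1$ on $\{|t|<1\}$ and by $1/t$ on $\{|t|>1\}$. So its first Chern form $h$ is supported in $\{|t|=1\}$. For all forms $\alpha$ on $W$ and $\beta$ on $X$ we obtain
$$[\log|t|\,h\wedge\alpha]=0,\qquad \mathrm{pr}_*[\log|t|\,\mathrm{pr}^*\beta]=0,\tag{2.3}$$
the second equation by degree.

**Lemma 2.4.** *For $t\colon W\to\mathbb P^1$ and two choices of norms on $W$,*
$$[\log|t|\,(\varphi(\overline E)-\varphi(\overline E{}'))]=\widetilde\varphi_{\operatorname{div}t}(\overline E,\overline E{}').\tag{2.5}$$
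*Moreover, (2.1) can be computed with any norms on $\mathrm{pr}^*E$ having the given restrictions at $0$ and $\infty$, and $\widetilde\varphi(\overline E,\overline E{}')+\widetilde\varphi(\overline E{}',\overline E{}'')=\widetilde\varphi(\overline E,\overline E{}'')$.*

*Proof.* Join $\overline E$ to $\overline E{}'$ on $W\times\mathbb P^1$, with parameter $u$, and apply (2.2). This gives (2.5). Now take $W=X\times\mathbb P^1$, let $\overline E$ be any norms on $\mathrm{pr}^*E$, and let $\overline E{}'=\mathrm{pr}^*\overline E{}''$. By (2.3),
$$\mathrm{pr}_*[\log|t|\,\varphi(\overline E)]=\widetilde\varphi(\overline E_0,\overline E{}'')-\widetilde\varphi(\overline E_\infty,\overline E{}'').$$
The other two assertions follow. $\square$

We use Deligne's category $V(X)$ of virtual vector bundles [11, §4]. An *additive functor* from $V(X)$ to torsors under an abelian group $A$ assigns a torsor to each vector bundle, functorially for isomorphisms. It also assigns an isomorphism $\Lambda(E)\cong\Lambda(S)+\Lambda(Q)$ to each short exact sequence, compatibly with filtrations and direct sums.

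Additive functors, and isomorphisms between them, extend canonically to bounded complexes with their quasi-isomorphisms, and to coherent sheaves with a finite locally free resolution [11], [20]. Two isomorphisms between given additive functors differ by a homomorphism $K_0(X)\to A$. For projective morphisms of smooth varieties, $Rf_*$ induces functors $f_!\colon V(X)\to V(Y)$ that are compatible with composition.

**Definition 2.6.** A *weight* $\psi$ is a power series in the Chern classes of some auxiliary vector bundles. We denote by $\Lambda_X(E;\psi)$ the $\widetilde D(X)$-torsor generated by symbols $\overline E\cdot\psi$, one for each choice of norms on $E$ and on the auxiliary bundles. The difference of two symbols is the Bott-Chern class of $\operatorname{ch}(E)\psi$. The *curvature* of $\overline E\cdot\psi+\eta$ is the current $[\operatorname{ch}(\overline E)\psi]+dd^c\eta$.

For a strict sequence we set $\overline E\cdot\psi=\overline S\cdot\psi+\overline Q\cdot\psi$. By lemma 2.4 and the Whitney formula on $X\times\mathbb P^1$, the resulting isomorphism of torsors does not depend on the norms. Hence $\Lambda_X(-;\psi)$ is an additive functor. A normed resolution of a sheaf $F$ gives an element of $\Lambda_X(F;\psi)$, and a strictly exact complex gives the zero element of $\Lambda_X(0;\psi)=\widetilde D(X)$. In the same way, strict sequences identify the torsors with weights $\psi\operatorname{Td}(E)$ and $\psi\operatorname{Td}(S)\operatorname{Td}(Q)$.

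When several varieties are proper over one base, their torsors are tacitly pushed forward to that base. We omit $\psi$ when no confusion can arise.

Let $t\colon W\to\mathbb P^1$ have divisor $W_0-W_\infty$, and let $E$ be a bounded complex of vector bundles on $W$. We define the *transport*
$$\theta_t\colon\Lambda_{W_0}(E)\longrightarrow\Lambda_{W_\infty}(E),\qquad \overline E|_{W_0}\longmapsto\overline E|_{W_\infty}+[\log|t|\operatorname{ch}(\overline E)\psi].\tag{2.7}$$
The components on which $E$ is acyclic contribute canonically trivial torsors, and are omitted.

**Lemma 2.8.**

1. *The transport does not depend on the norms. It is an isomorphism of additive functors, and it preserves curvatures.*
2. *Let $b\colon W'\to W$ be proper and birational, and an isomorphism near the support of $E$. Then the inverse image of norms identifies the torsors of $E$ and $b^*E$, compatibly with transport.*
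3. *If $(t,u)\colon W\to\mathbb P^1\times\mathbb P^1$ is flat, the two transports from the fibre over $(0,0)$ to the fibre over $(\infty,\infty)$ along the sides of the square agree.*

*Proof.* The first assertion follows from (2.5), the Whitney formula and A2. By A1, the direct image of a Bott-Chern class formed on a cycle $Z'$ from inverse images is the Bott-Chern class formed on $b_*Z'$. Since $b_*\operatorname{div}t=\operatorname{div}t$, this gives the second assertion. The third is equation (2.2). $\square$

Any two compactifications of a neighbourhood of the support are dominated by a third. Thus, for weights that come from the base, torsors and transports depend only on such a neighbourhood.

## 3. Projective bundles and Koszul complexes

This section contains the computations that are specific to the non-archimedean case. Let $\overline E$ have rank $r+1$, let $\pi\colon\mathbb P(E)\to X$ be the projection, and give $\mathcal O(-1)\subset\pi^*E$ the induced norm. Put $\xi=c_1(\overline{\mathcal O}(1))$.

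**Proposition 3.1.** *The direct image of a polynomial in $\xi$ is the polynomial in the forms $c_i(\overline E)$ given by the usual formula of intersection theory.*

*Proof.* The bundle $\overline E(1)$ has a section of norm one, so $c_{r+1}(\overline E(1))=0$. For $j<r$ we have $\pi_*[\xi^j]=0$ by degree. It remains to see that $\pi_*[\xi^r]=[1]$. Locally on $X$ choose a subbundle $S\subset E$ of rank $r$. Let $\sigma$ be the section of $(E/S)(1)$ that defines $\mathbb P(S)$. Multiply the Poincaré-Lelong formula for $\sigma$ by $\xi^{r-1}$ and apply $\pi_*$. The terms containing $\log\|\sigma\|$ or $c_1(\overline{E/S})$ vanish by degree. We conclude by induction on $r$. $\square$

**Lemma 3.2.** *Let $S\subset E$ be a subbundle of rank $r$, and let $\sigma$ be as above, with the induced norms. Then $\pi_*[\log\|\sigma\|\,\xi^j]=0$ for all $j\ge0$.*

*Proof.* We have $\|\sigma\|\le1$. Let $v$ be a frame of $\mathcal O(-1)$ near a point where $\|\sigma\|<1$. There is a local section $w$ of $\pi^*S$ with $\|v-w\|<\|v\|$ near that point. Then $w\otimes v^{-1}$ is a section of $\overline S(1)$ of norm one. Hence $c_r(\overline S(1))$ vanishes on $\{\|\sigma\|<1\}$, and $[\log\|\sigma\|\,c_r(\overline S(1))]=0$. Since $c_r(\overline S(1))$ is monic of degree $r$ in $\xi$, we are reduced to the case $j<r$, where the current vanishes by degree. $\square$

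Let $\sigma$ be a section of a normed bundle $\overline V$ of rank $r$, with $\|\sigma\|\le1$. Its Koszul complex $K(\sigma)=\bigwedge^*\overline V{}^\vee$ satisfies $\operatorname{ch}K(\sigma)=c_r(\overline V)\operatorname{Td}^{-1}(\overline V)$. It is strictly exact at the points where $\|\sigma\|=1$. Indeed, at such a point one can take as homotopy the product with a covector of norm one whose value on $\sigma$ is $1$.

Let $\overline N$ be a normed bundle on $X$. Put $P=\mathbb P(N\oplus1)$, with zero section $s$. The map $\mathcal O(-1)\to N$ is a section $x$ of $\overline N(1)$ of norm at most one. We write $K(\overline N)=K(x)$. It is a resolution of $s_*\mathcal O_X$. In intersection theory the top Chern class of $N(1)$ is the class of the zero section. Therefore proposition 3.1 gives
$$\pi_*[\operatorname{ch}K(\overline N)]=[\operatorname{Td}^{-1}(\overline N)].\tag{3.3}$$
We define the *Thom isomorphism* by
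$$\mathrm{Th}_N\colon\Lambda_X(F;\psi\operatorname{Td}^{-1}N)\longrightarrow\Lambda_P(s_*F;\psi),\qquad \overline F\cdot\psi\operatorname{Td}^{-1}(\overline N)\longmapsto(\pi^*\overline F\otimes K(\overline N))\cdot\psi.$$

**Proposition 3.4.**

1. *The map $\mathrm{Th}_N$ does not depend on the norms. It is an isomorphism of additive functors, it preserves curvatures, and it commutes with the transport along any $t\colon X\to\mathbb P^1$.*
2. *We have $\mathrm{Th}_{N'\oplus N''}=\mathrm{Th}_{N''}\circ\mathrm{Th}_{N'}$.*

*Proof.* The first assertion follows from (3.3) and remark 1.2, applied on $X$ and on $X\times\mathbb P^1$.

For the second, put $\overline N=\overline N{}'\oplus\overline N{}''$. We work on a compactification of the total space of $N$ that dominates $P$ and $\mathbb P(N'\oplus1)\times_X\mathbb P(N''\oplus1)$. The linear projections induce maps $\mathcal O(-1)\to\mathcal O'(-1)$ and $\mathcal O(-1)\to\mathcal O''(-1)$ between the tautological bundles. They have norm at most one, and they are isometries where $\|x\|<1$. Thus we obtain a morphism of resolutions
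$$K(x)\longrightarrow K((x',x''))=K(\overline N{}')\otimes K(\overline N{}'')$$
of norm at most one, which is an isometry where $\|x\|<1$.

Where $\|x\|=1$ we also have $\|(x',x'')\|=1$, so both complexes are strictly exact. The usual contracting homotopy of the cone is built from the two homotopies and the morphism, and by the ultrametric inequality it has norm at most one. Hence the cone is strictly exact everywhere, and the two resolutions define the same element. $\square$

We end with a deformation of a strict sequence $0\to\overline S\to\overline E\to\overline Q\to0$. On $X\times\mathbb P^1$ put
$$\widetilde E=E\times_QQ(-\infty)\subset\overline E\oplus\overline Q(-\infty),\tag{3.5}$$
with the induced norm. It restricts to $\overline E$ at $0$ and to $\overline S\oplus\overline Q$ at $\infty$. Since $\mathcal O(-\infty)\to\mathcal O$ has norm at most one, the sequence $0\to\overline S\to\widetilde E\to\overline Q(-\infty)\to0$ is strict. So the Chern forms of $\widetilde E$ are polynomials in $h$ with coefficients coming from $X$, and (2.3) applies to them.

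## 4. Theories of analytic torsion classes

We now state the main theorem and prove the uniqueness. For a smooth variety $X$ we write $\mathbb L_X(F)=\Lambda_X(F;\operatorname{Td}T_X)$.

**Definition 4.1.** A *theory of analytic torsion classes* assigns, to each projective morphism $f\colon X\to Y$ of smooth varieties, an isomorphism of additive functors on $V(X)$
$$\tau_f\colon f_*\mathbb L_X(F)\longrightarrow\mathbb L_Y(f_!F),$$
with the following properties.

1. (Transitivity) $\tau_{gf}=\tau_g\circ\tau_f$.
2. (Normalization) Let $i\colon D\to M$ be a smooth divisor, let $s$ be the canonical section of $L=\mathcal O(D)$, and let $E$ be a vector bundle on $M$. For any norms on $E$, $L$ and $T_M$, with $\psi=\operatorname{Td}(\overline T_M)$,
$$\tau_i\big(i^*\overline E\cdot\psi\operatorname{Td}^{-1}\overline L\big)=(\overline E-\overline E\otimes\overline L{}^{-1})\cdot\psi+[\log\|s\|\operatorname{ch}(\overline E)\,\psi\operatorname{Td}^{-1}(\overline L)].\tag{4.2}$$

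With the notation of the introduction, the *analytic torsion class* is
$$T=\overline G\cdot\operatorname{Td}(\overline T_Y)-\tau_f\big(\overline F\cdot\operatorname{Td}(\overline T_X)\big)\in\widetilde D(Y).$$
Saying that $\tau_f$ is an isomorphism of additive functors amounts to the anomaly formulas for $T$, in all the norms, together with its additivity for exact sequences.

**Theorem 4.3.** *There is a unique theory of analytic torsion classes. Its maps $\tau_f$ preserve curvatures; that is, $T$ satisfies equation (0.1).*

The existence is proved in sections §5 to §7. The uniqueness follows by applying the next theorem to the difference of two theories.

**Theorem 4.4** (Rigidity). *Let $k$ be an infinite field. Let $H$ be a covariant functor from smooth $k$-varieties and projective morphisms to abelian groups. Suppose that for each $f\colon X\to Y$ we are given a homomorphism $\Delta_f\colon K_0(X)\to H(Y)$, such that*
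$$\Delta_{gf}=\Delta_g\circ f_!+g_*\circ\Delta_f,$$
*and such that $\Delta_i\circ i^*=0$ whenever $i$ is the inclusion of a smooth divisor. Then every $\Delta_f$ is zero.*

*Proof.* Replace $H(Y)$ by $\operatorname{Hom}(K_0(Y),H(Y))$, with $(f_*m)(y)=f_*(m(f^*y))$, and replace $\Delta_f(x)$ by $y\mapsto\Delta_f(xf^*y)$. The hypotheses are preserved. Now $H(Y)$ is a $K_0(Y)$-module, and $f_*$ and $\Delta_f$ are $K_0(Y)$-linear. For a vector bundle $N$ on $X$ put $\kappa(N)=\pi_*\Delta_s(1)\in H(X)$, where $s$ and $\pi$ are the zero section and the projection of $\mathbb P(N\oplus1)$.

*Step 1.* For a closed immersion $i\colon X\to M$ with normal bundle $N$ we claim that
$$\Delta_i(x)=i_*(x\,\kappa(N)).\tag{4.5}$$
Let $W$ be the blow-up of $M\times\mathbb P^1$ along $X\times\infty$, and let $j\colon X\times\mathbb P^1\to W$ be the natural immersion. Consider the divisors $k_0\colon M\to W$, $k_\infty\colon\mathbb P(N\oplus1)\to W$ and $\iota_0,\iota_\infty\colon X\to X\times\mathbb P^1$. The classes $i_!x$ and $s_!x$ are restrictions of $j_!\mathrm{pr}^*x$, and $x$ is a restriction of $\mathrm{pr}^*x$. Since $k_0i=j\iota_0$ and $k_\infty s=j\iota_\infty$, we get
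$$k_{0*}\Delta_i(x)=\Delta_j(\iota_{0!}x)=\Delta_j(\iota_{\infty!}x)=k_{\infty*}\Delta_s(x).$$
Taking direct images to $M$ gives (4.5). For a line bundle $\kappa$ is zero by hypothesis. So $\Delta_i=0$ for every smooth divisor.

*Step 2.* Let $u\colon D\to X$ be a smooth divisor. Factor $su$ also through the divisor $\mathbb P(u^*N\oplus1)$. Computing $\pi_*\Delta_{su}(1)$ in the two ways gives
$$[\mathcal O_D]\,\kappa(N)=u_*\kappa(u^*N).\tag{4.6}$$
Now let $L\subset N$ be a line subbundle. Factor $s$ as the inclusion of the divisor $X$ in $\mathbb P(L\oplus1)$, followed by an immersion with normal bundle $(N/L)(1)$. Then (4.5) and (4.6) give $\kappa(N)=\kappa(N/L)$.

*Step 3.* We prove that $\kappa(N)=0$ by induction on the rank $r\ge2$. By step 2 this holds if $N$ has a line subbundle. In general write $N=b^*N_0$, where $b\colon X\to B$ is a smooth morphism to a smooth variety; the identity is one such choice. We use a second induction, on $\dim B$.

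For $A$ sufficiently ample, a general section of $N_0\otimes A$ has a zero scheme $B_0$ that is smooth of codimension $r$, or empty. In the second case we are done. Otherwise let $W$ be the blow-up of $X\times\mathbb P^1$ along $b^{-1}(B_0)\times\infty$. Its fibre at infinity is $\widetilde X+P$, where $\widetilde X$ is the blow-up of $X$ and $P$ is the exceptional divisor. On $\widetilde X$ the inverse image of $N$ has a line subbundle. On $P$ it comes from $B_0$ by a smooth morphism. So $\kappa$ vanishes on both. In $K_0(W)$ we have
$$[\mathcal O_{W_0}]=[\mathcal O_P]+[\mathcal O(-P)][\mathcal O_{\widetilde X}].$$
Multiply this equation by $\kappa$ of the inverse image of $N$ on $W$, use (4.6), and take direct images to $X$. We obtain $\kappa(N)=0$. Thus $\Delta$ vanishes for all closed immersions.

*Step 4.* Let $\pi\colon\mathbb P^n_Y\to Y$ be the projection, and put $a_n(Y)=\Delta_\pi(1)$. The classes $e_m$ of the linear subspaces $\mathbb P^m_Y$ are a basis of $K_0(\mathbb P^n_Y)$ over $K_0(Y)$, and $\Delta_\pi(e_m)=a_m(Y)$. Assume that $a_m=0$ for all $m<n$ and all bases.

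Put $Y'=\mathbb P^n_Y$, and let $\iota\colon Y\to Y'$ be a constant section. Write the class of the diagonal section of $\mathbb P^n_{Y'}$ as $\sum b_me_m$. Restriction to a constant section shows that $b_n=\iota_!1$. The diagonal section followed by the projection is the identity, so $b_na_n(Y')=0$. On the other hand, the two factorizations of $\mathbb P^n_Y\to Y\to Y'$, through $Y$ and through $\mathbb P^n_{Y'}$, give $b_na_n(Y')=\iota_*a_n(Y)$. Taking direct images to $Y$ we find $a_n(Y)=0$.

Every projective morphism is a closed immersion followed by such a projection. This finishes the proof. $\square$

## 5. Singular Bott-Chern classes

In this section we construct $\tau_i$ for a closed immersion $i\colon X\to M$ of smooth varieties, with normal bundle $N$.

Let $W$ be the blow-up of $M\times\mathbb P^1$ along $X\times\infty$, and let $j\colon X\times\mathbb P^1\to W$ be the natural immersion. We have $W_0=M$ and $W_\infty=P+\widetilde M$. Using the parameter $1/t$ we identify $P$ with $\mathbb P(N\oplus1)$.

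For a coherent sheaf $F$ on $X$, a resolution of $j_*\mathrm{pr}^*F$ restricts to a resolution of $i_*F$ on $M$, to a resolution of $s_*F$ on $P$, and to an acyclic complex on $\widetilde M$. Hence, with $\psi=\operatorname{Td}T_M$, the transport is an isomorphism
$$\theta_{X/M}\colon\Lambda_M(i_*F;\psi)\longrightarrow\Lambda_P(s_*F;\psi).$$
The normal exact sequence identifies $\mathbb L_X(F)$ with $\Lambda_X(F;\psi\operatorname{Td}^{-1}N)$.

**Definition 5.1.** We put $\tau_i=\theta_{X/M}^{-1}\circ\mathrm{Th}_N$. The associated class $T$ is the *singular Bott-Chern class*.

By lemma 2.8 and proposition 3.4, $\tau_i$ is an isomorphism of additive functors that preserves curvatures.

**Proposition 5.2.** *The maps $\tau_i$ satisfy equation (4.2).*

*Proof.* Take $X=D$. Let $\widetilde s$ be the canonical section of $\widetilde L=\mathcal O_W(D\times\mathbb P^1)=L(-P)$. The ideal of $P$ is generated near infinity by $1/t$ and $s$. Therefore
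$$\|\widetilde s\|=\|s\|\,\frac{\max(1,|t|)}{\max(1,|t|\,\|s\|)}$$
defines a norm on $\widetilde L$. Its restriction to $D\times\mathbb P^1$ is $\overline L(-\infty)$. The complex $\widetilde L^{-1}\to\mathcal O$ restricts to $\overline L{}^{-1}\to\mathcal O$ on $M$, to $K(\overline N)$ on $P$, and to an isometry on $\widetilde M$.

Put $\alpha=\operatorname{ch}(\overline E)\,\psi\operatorname{Td}^{-1}(\widetilde L)$. By (2.7), the left hand side of (4.2) is $(\overline E-\overline E\otimes\overline L{}^{-1})\cdot\psi$ minus the direct image of $[\log|t|\,c_1(\widetilde L)\alpha]$. By A3,
$$-[\log|t|\,c_1(\widetilde L)\alpha]=\log\|\widetilde s\|\,\alpha\,(\delta_M-\delta_P-\delta_{\widetilde M})-\log|t|\,\alpha\,\delta_{D\times\mathbb P^1}.$$
The term on $M$ is the last term of (4.2). The term on $\widetilde M$ is zero because $\|\widetilde s\|=1$ there. The term on $P$ has direct image zero by lemma 3.2, and the term on $D\times\mathbb P^1$ has direct image zero by (2.3). $\square$

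## 6. Transitivity

We turn to compositions of closed immersions. Over $\mathbb C$, the comparison of the two compactifications of $N'\oplus N''$ produces the characteristic class $\rho$ of [8, §8]. Here proposition 3.4 shows that they give the same Thom element, and this shortens the argument.

**Theorem 6.1.** *For closed immersions $Z\to X\to M$ of smooth varieties we have $\tau_{Z/M}=\tau_{X/M}\circ\tau_{Z/X}$.*

*Proof.* Fix a norm on $T_M$ and put $\psi=\operatorname{Td}(\overline T_M)$. Give the induced norms to $T_X$, $T_Z$, and to $N'=N_{Z/X}$, $N=N_{Z/M}$ and $N''=N_{X/M}$. Then $0\to\overline N{}'\to\overline N\to\overline N{}''|_Z\to0$ is strict. For a normed bundle $\overline F$ on $Z$ let
$$\lambda=\overline F\cdot\operatorname{Td}(\overline T_Z)=\overline F\cdot\psi\operatorname{Td}^{-1}(\overline N).$$

Let $W_1$ be the deformation space of $X\subset M$, with parameter $t$. Let $W$ be the deformation space of $Z\times\mathbb P^1\subset W_1$, with parameter $u$. The morphism $t\colon W_1\to\mathbb P^1$ is flat, and it is smooth along $Z\times\mathbb P^1$. So the second deformation commutes with restriction to the fibres of $t$, and $W$ is flat over $\mathbb P^1\times\mathbb P^1$. We apply lemma 2.8 to the direct image of $F$ from $Z\times\mathbb P^1\times\mathbb P^1$.

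The transports along the sides $t=0$ and $u=0$ are $\theta_{Z/M}$ and $\theta_{X/M}$. Write $\theta'$ and $\theta''$ for the transports along $u=\infty$ and $t=\infty$. Then
$$\theta'\circ\theta_{Z/M}=\theta''\circ\theta_{X/M}.\tag{6.2}$$
To describe these two sides, choose local equations $x$ of $X$ and $(x,y)$ of $Z$. Near the corner $(\infty,\infty)$, normal coordinates to the support in $W$ are $(utx,uy)$.

Near the support, the side $u=\infty$ is the normal bundle of $Z\times\mathbb P^1$ in $W_1$. This is the bundle $\widetilde N$ of (3.5). By proposition 3.4 (1) and equation (2.3),
$$\theta'(\mathrm{Th}_N\lambda)=\mathrm{Th}_{N'\oplus N''}\lambda.$$

Near the support, the side $t=\infty$ is the deformation space of $Z$ in the total space of $N''$. The coordinates above identify it, near the support, with the total space of $N''(-\infty)$ over the deformation space of $Z\subset X$. By (2.3), the twist by $\mathcal O(-\infty)$ does not affect the transport. Hence proposition 3.4 (1) gives
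$$\theta''\circ\mathrm{Th}_{N''}=\mathrm{Th}_{N''}\circ\theta_{Z/X}.$$

Therefore the left hand side of (6.2) sends $\tau_{Z/M}\lambda$ to $\mathrm{Th}_{N'\oplus N''}\lambda$, and the right hand side sends $\tau_{X/M}\tau_{Z/X}\lambda$ to $\mathrm{Th}_{N''}\mathrm{Th}_{N'}\lambda$. These two elements agree by proposition 3.4 (2). $\square$

## 7. Projective morphisms and Quillen norms

In this section we treat projective spaces, complete the proof of theorem 4.3, and make the comparison with integral models.

Let $\pi\colon\mathbb P^n_Y\to Y$ be the projection. We give $\mathcal O(1)$ and $T_{\mathbb P^n}$ the norms induced by the maximum norm of $K^{n+1}$, and we give $T_Y\oplus T_{\mathbb P^n}$ a direct sum norm. By proposition 3.1, the direct image of $\operatorname{ch}(\overline{\mathcal O}(-m))\operatorname{Td}(\overline T_{\mathbb P^n})$ is $1$ for $m=0$ and $0$ for $1\le m\le n$.

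By Quillen's projective bundle theorem [23, §8], the functors $G\mapsto\pi^*G(-m)$, $0\le m\le n$, give an equivalence $V(Y)^{n+1}\to V(\mathbb P^n_Y)$. Moreover $\pi_!\pi^*G=G$, and $\pi_!\pi^*G(-m)=0$ for $1\le m\le n$. So there is a unique isomorphism of additive functors $\tau_\pi$ with
$$\tau_\pi\big(\pi^*\overline G(-m)\cdot\operatorname{Td}\big)=\begin{cases}\overline G\cdot\operatorname{Td}(\overline T_Y),&m=0,\\ 0,&1\le m\le n.\end{cases}$$
The direct images just computed show that it is independent of the norms on $G$ and $T_Y$, and that it preserves curvatures.

**Lemma 7.1.**

1. *The two ways of projecting $\mathbb P^n\times\mathbb P^{n'}\times Y$ to $Y$ give the same composite of maps $\tau$.*
2. *For a closed immersion $i$ we have $\tau_\pi\circ\tau_{1\times i}=\tau_i\circ\tau_\pi$.*
3. *For a section $s\colon Y\to\mathbb P^n_Y$ we have $\tau_\pi\circ\tau_s=\mathrm{id}$.*

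*Proof.* It is enough to check each equality on generators of $K_0$. The first is then immediate. For the second use the bundles $\pi^*G(-m)$. The deformation space and the Koszul complex of $1\times i$ are the products of those of $i$ with $\mathbb P^n$. So each current that occurs in $\tau_{1\times i}$ is obtained from the corresponding one for $\tau_i$ by inserting the factor $\operatorname{ch}(\overline{\mathcal O}(-m))\operatorname{Td}(\overline T_{\mathbb P^n})$. Integration over $\mathbb P^n$ gives the result.

We prove the third. The section is a line subbundle $L\subset E=\mathcal O_Y^{n+1}$. Put $Q=E/L$, with the induced norms. The normal bundle of $s$ is $\overline N=\overline Q\otimes\overline L{}^{-1}=s^*\overline T_{\mathbb P^n}$. Let $\psi=\operatorname{Td}(\overline T_Y\oplus\overline T_{\mathbb P^n})$.

We first check that $\overline F\cdot\operatorname{Td}(\overline T_Y)=\overline F\cdot\psi\operatorname{Td}^{-1}(\overline N)$. Give $T_Y\oplus N$ a second norm, for which the graph of $ds$ is isometric to $\overline T_Y$ and orthogonal to $\overline N$. For this norm the normal exact sequence is strict. Both norms make $0\to\overline N\to T_Y\oplus N\to\overline T_Y\to0$ strict, so they define the same element. This gives the equality.

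Now form the bundle $\widetilde E$ of (3.5) and put $\widetilde P=\mathbb P(\widetilde E)$. The two components of $\widetilde E\subset E\oplus Q(-\infty)$ give maps
$$\gamma\colon\mathcal O_{\widetilde P}(-1)\to E,\qquad\sigma\colon\mathcal O_{\widetilde P}(-1)\to Q(-\infty),\qquad\max(\|\gamma\|,\|\sigma\|)=1.$$
The variety $\widetilde P$ is an elementary transform of $\mathbb P^n_Y\times\mathbb P^1$. More precisely, the deformation space $W$ of $s$ maps to $\widetilde P$. This map is the identity for $t\ne\infty$, it identifies $P$ with $\widetilde P_\infty$, and it contracts $\widetilde M$ into the locus $\gamma=0$.

Thus, on $W$, the complex $K(\sigma)$ resolves the structure sheaf of $Y\times\mathbb P^1$. It restricts to $K(\overline N)$ on $P$, and it is strictly exact on $\widetilde M$. Its restriction $K_0$ to $t=0$ has terms $\pi^*\bigwedge^m\overline Q{}^\vee(-m)$. By definition $\tau_\pi$ sends $(\pi^*\overline F\otimes K_0)\cdot\psi$ to $\overline F\cdot\operatorname{Td}(\overline T_Y)$. It remains to prove that
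$$[\log|t|\operatorname{ch}(\overline F)\operatorname{ch}(K(\sigma))\,\psi]$$
has direct image zero on $Y$.

The form $\psi$ is a polynomial in $\xi=c_1(\overline{\mathcal O}_{\mathbb P^n}(1))$ with coefficients from $Y$. Put $\widetilde\xi=c_1(\overline{\mathcal O}_{\widetilde P}(1))$. The form $\operatorname{ch}K(\sigma)$ is a multiple of the top Chern form $c_n$ of the bundle of which $\sigma$ is a section. This form vanishes on the open set $\{\|\gamma\|<1\}$, because $\|\sigma\|=1$ there. On $W$ we can regard $\gamma$ as a map $\mathcal O_{\widetilde P}(-1)\to\mathcal O_{\mathbb P^n}(-1)$. Multiplying its Poincaré-Lelong formula by $c_n$ we obtain $[c_n\wedge(\widetilde\xi-\xi)]=0$.

So we may replace $\xi$ by $\widetilde\xi$ and integrate on $\widetilde P$. By proposition 3.1, the integral along the fibres of $\widetilde P\to Y\times\mathbb P^1$ is $\log|t|$ times a polynomial in $h$ with coefficients from $Y$. Its direct image vanishes by (2.3). $\square$

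*Proof of the existence in theorem 4.3.* Factor $f=\pi i$, where $i$ is a closed immersion into the product of $Y$ with finitely many projective spaces. By lemma 7.1 (1), $\tau_\pi$ is defined for such a product. Put $\tau_f=\tau_\pi\tau_i$.

Suppose that $i'\colon X\to\mathbb P^n_M$ lifts a closed immersion $i\colon X\to M$. Then $i'=(1\times i)s$ for a section $s$ of $\mathbb P^n_X$. By theorem 6.1 and lemma 7.1,
$$\tau_\pi\tau_{i'}=\tau_\pi\tau_{1\times i}\tau_s=\tau_i\tau_\pi\tau_s=\tau_i.$$
Comparing two factorizations of $f$ with their product, we see that $\tau_f$ does not depend on the factorization.

Given factorizations $f=\pi i$ and $g=\pi'j$, we have
$$\tau_g\tau_f=\tau_{\pi'}\tau_j\tau_\pi\tau_i=\tau_{\pi'}\tau_\pi\tau_{1\times j}\tau_i=\tau_{gf}.$$
The normalization is proposition 5.2. All the maps used preserve curvatures. $\square$

When $Y=\operatorname{Spec}K$ we have $\widetilde D(Y)=\mathbb R$. By A3, $\widetilde{\operatorname{ch}}(\overline G,\overline G{}')=\log(\|e\|'/\|e\|)$ for a generator $e$ of $\det G$. So $\mathbb L_Y(G)$ is the set of all real-valued norms on $\det G$. For $X$ projective and $\lambda\in\mathbb L_X(F)$, we call $\tau_f(\lambda)$ the *Quillen norm* on $\det R\Gamma(X,F)$.

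**Theorem 7.2.** *Let $i\colon\mathcal X\to\mathbb P^n_{K^\circ}$ be a regular closed immersion, where $\mathcal X$ is flat over the valuation ring $K^\circ$ and has smooth generic fibre $X$. Let $\mathcal F$ be a vector bundle on $\mathcal X$. Put $\lambda=\overline F\cdot\operatorname{Td}(\overline T_{\mathbb P^n})\operatorname{Td}^{-1}(\overline N)$, with the norms induced by the model. Then the unit ball of the Quillen norm is $\det R\Gamma(\mathcal X,\mathcal F)$.*

If $\mathcal X$ is smooth, then $\lambda=\overline F\cdot\operatorname{Td}(\overline T_X)$ for the norm induced by $T_{\mathcal X}$.

*Proof.* An acyclic bounded complex of vector bundles on a projective model induces a strictly exact complex. Hence perfect complexes on models define elements of our torsors, in an additive way.

The deformation space of $i$ is a model $\mathcal W$ of $W$, flat over $\mathbb P^1_{K^\circ}$. Resolve the direct image of $\mathcal F$ on $\mathcal W$. The three restrictions described in section §5 are valid on the model. Therefore $\tau_i(\lambda)$ differs from the element defined by $i_*\mathcal F$ by the direct image of $[\log|t|\,\alpha]$, where $\alpha$ is a polynomial in the Chern forms of vector bundles on $\mathcal W$.

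By proposition 3.1, $\alpha$ is the direct image of a polynomial in first Chern forms of line bundles on a product of flag bundles over $\mathcal W$. This product is flat over $\mathbb P^1_{K^\circ}$, so $t$ is a unit at the generic points of its special fibre. By A4 we get $\int\log|t|\,\alpha=0$.

Finally, $\tau_\pi$ sends the element defined by a perfect complex on $\mathbb P^n_{K^\circ}$ to the norm defined by the determinant of its cohomology. Indeed, both constructions are additive, and they agree on the generators $\mathcal O(-m)$, $0\le m\le n$. $\square$

**Remark 7.3.** The theory also applies to the δ-metrics of [19] on line bundles, which include the canonical metrics on abelian varieties. Let $\overline L$ be δ-metrized and let $\overline L{}'$ be a norm on $L$, with Chern forms $c$ and $c'$. Then
$$\overline L{}'\cdot\operatorname{Td}(\overline T_X)+\Big[\log\frac{\|\cdot\|'}{\|\cdot\|}\;\frac{e^c-e^{c'}}{c-c'}\operatorname{Td}(\overline T_X)\Big]$$
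is an element of $\mathbb L_X(L)$ with curvature $[e^c\operatorname{Td}(\overline T_X)]$.

## 8. The arithmetic Riemann-Roch theorem

In this last section we combine the places. Let $k$ be an infinite field, and let $\Sigma$ be any set of embeddings $v\colon k\to K_v$. Each $K_v$ is either $\mathbb C$ or a field as in the previous sections. A normed bundle on a $k$-variety now has a norm at each $v$, which is a smooth hermitian metric if $K_v=\mathbb C$.

Over $\mathbb C$ we use smooth forms, real currents and $dd^c=\frac i\pi\partial\bar\partial$. The Poincaré-Lelong formula, A3 and lemma 2.4 are then classical, and the torsors are defined as before. The only change is that the additivity isomorphism is corrected by the usual Bott-Chern class $\mathrm{pr}_*[\log|t|\,\varphi(\widetilde E)]$. Here $\widetilde E$ is the bundle (3.5), with any metric having the stated restrictions. At a non-archimedean place this correction is zero.

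At an archimedean place we use the following result of Burgos Gil, Freixas and Liţcanu [6]. The homogeneous singular Bott-Chern classes of [8] extend to classes $T^h$ for all projective morphisms of smooth complex varieties. These classes satisfy the anomaly formulas, additivity, the projection formula and transitivity. For the Koszul resolution of a divisor, $T^h=-\log\|s\|\operatorname{Td}^{-1}(\overline L)$ [8, §9]. Thus $T^h\operatorname{Td}(\overline T_Y)$ defines a theory in the sense of definition 4.1. By theorem 4.4 it is the only one.

We put $\widetilde D(X)=\prod_v\widetilde D(X_v)$ and $\mathbb L_X(F)=\prod_v\mathbb L_{X_v}(F_v)$, and we let $\tau_f$ be the product of the local maps.

For a $k$-variety $W$, the *arithmetic Chow group* $\widehat{\operatorname{CH}}(W)$ is the quotient of $Z_*(W)_{\mathbb Q}\oplus\widetilde D(W)$ by the rational span of the pairs $(\operatorname{div}\phi,([-\log|\phi|_v])_v)$. Here $\phi$ runs over the non-zero rational functions on subvarieties. We write $\mathrm a(\eta)=(0,\eta)$ and $\omega(Z,g)=\delta_Z+dd^cg$.

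These groups are covariant for proper morphisms. Indeed, if $b$ lowers the dimension then $b_*[\log|\phi|]$ vanishes by degree. If $b$ is generically finite, then $b_*[\log|\phi|]=[\log|\mathrm N\phi|]$, as one sees from A1 on a normal closure.

A normed line bundle acts by
$$\widehat c_1(\overline L)(Z,g)=\big(\operatorname{div}s,\ -\log\|s\|\,\delta_Z+c_1(\overline L)g\big),$$
where $Z$ is integral and $s$ is a rational section of $L|_Z$. We can choose $s$ so that its divisor meets any given divisor properly. Then A3 and [15, Theorem 2.4] show that two such operators commute on $Z$. Taking one of the bundles to be trivial shows that they respect the relations. They satisfy the projection formula.

For higher rank we use Segre classes, following [13] and [16].

**Lemma 8.1.** *For $\varphi$ as in section §2 and a cycle $Z$ on $W$, there are classes $\widehat\varphi(\overline E)\cap Z\in\widehat{\operatorname{CH}}(W)$, linear in $\varphi$ and $Z$, with the following properties.*

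1. *They satisfy the projection formula for proper morphisms.*
2. *$\widehat c_1(\overline L)(\widehat\varphi\cap Z)=\widehat\varphi\cap\operatorname{div}s-\mathrm a(\log\|s\|\,\varphi\,\delta_Z)$ for a rational section $s$ of $L|_Z$.*
3. *If all the bundles are orthogonal sums of line bundles, then $\widehat\varphi$ is the corresponding polynomial in the operators $\widehat c_1$.*

*Proof.* Let $E$ have rank $r$, and put $\widehat\xi=\widehat c_1(\overline{\mathcal O}(1))$ on $\mathbb P(E)$. At every place $\pi_*\xi^{r-1+j}$ is the Segre form $s_j(\overline E)$, by proposition 3.1 and by [8, §3].

Suppose first that $\overline E=\bigoplus\overline L_i$. Cutting successively by the coordinate hyperplanes we obtain
$$\pi_*\big(\widehat\xi^{\,r-1+j}[\mathbb P(E|_Z)]\big)=s_j\big(\widehat c_1(\overline L_1),\dots,\widehat c_1(\overline L_r)\big)Z+\mathrm a(R_j\delta_Z).$$
Here $R_j$ is a combination of fibre integrals of $\log\|\sigma\|\,\xi^m$ over coordinate subbundles, with coefficients that are polynomials in the $c_1(\overline L_i)$. At a non-archimedean place $R_j=0$, by lemma 3.2. At an archimedean place $R_j$ is a universal polynomial in the $c_1(\overline L_i)$, by [8, §3]. Averaging over the orderings of the $L_i$, we make this polynomial symmetric. It then defines a closed form $R_j(\overline E)$ for every $\overline E$.

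For general $\overline E$ consider the operator
$$S_j(z)=\widehat\xi^{\,r-1+j}z-\mathrm a\big(R_j(\overline E)\,\xi^{r-1}\omega(z)\big).$$
Write $\varphi$ in terms of the classes $s_1,\dots,s_r$ of each bundle, which can be done in a unique way. For a monomial, take the fibre product over $Z$ of one projective bundle for each factor. Apply the corresponding operators $S_j$ to its fundamental cycle, and take the direct image. The first two properties follow from the projection formula and the commutativity of the operators $\widehat c_1$. The third follows by integrating over one factor at a time. $\square$

Let $\overline E$ be a normed family on $Z\times\mathbb P^1$. Property 2, for the trivial bundle and $s=t$, gives
$$\widehat\varphi(\overline E_0)\cap Z-\widehat\varphi(\overline E_\infty)\cap Z=\mathrm a\big(\mathrm{pr}_*[\log|t|\,\varphi(\overline E)]\big).\tag{8.2}$$

It follows that the classes $\widehat\varphi$ obey the formal rules for orthogonal sums and for twists by line bundles, and that $\widehat c_1(\overline L)\widehat\varphi=\widehat{c_1(L)\varphi}$. Indeed, after a birational modification of $Z$ all the bundles have complete flags. We deform them to orthogonal sums by means of (3.5). By (8.2) the difference of the two sides of each rule does not change, and for orthogonal sums it is zero by property 3.

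Together with (8.2), these rules show that, for $X$ smooth,
$$\rho_X\colon\mathbb L_X(F)\longrightarrow\widehat{\operatorname{CH}}(X),\qquad\overline F\cdot\operatorname{Td}(\overline T_X)+\eta\longmapsto\widehat{\operatorname{ch}(F)\operatorname{Td}(T_X)}\cap[X]+\mathrm a(\eta)$$
is well defined. It is additive for exact sequences and compatible with the identification of weights in section §2. In particular it extends to $V(X)$. We write the first term on the right as $\widehat{\operatorname{ch}}(\overline F)\widehat{\operatorname{Td}}(\overline T_X)$.

**Theorem 8.3.** *Let $f\colon X\to Y$ be a projective morphism of smooth $k$-varieties. Then $\rho_Y\circ\tau_f=f_*\circ\rho_X$. Equivalently, if $T_v$ is the analytic torsion class at $v$, the equation*
$$\widehat{\operatorname{ch}}(\overline G)\widehat{\operatorname{Td}}(\overline T_Y)=f_*\big(\widehat{\operatorname{ch}}(\overline F)\widehat{\operatorname{Td}}(\overline T_X)\big)+\mathrm a\big((T_v)_{v\in\Sigma}\big)$$
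*holds in $\widehat{\operatorname{CH}}(Y)$.*

*Proof.* For $\lambda\in\mathbb L_X(F)$ put $\Delta_f(F)=\rho_Y(\tau_f\lambda)-f_*\rho_X(\lambda)$. This does not depend on $\lambda$ and is additive in $F$. So it defines a homomorphism $K_0(X)\to\widehat{\operatorname{CH}}(Y)$. By transitivity, $\Delta_{gf}=\Delta_gf_!+g_*\Delta_f$.

In the situation of (4.2), put $\alpha=\operatorname{ch}(E)\operatorname{Td}(T_M)\operatorname{Td}^{-1}(L)$. The image under $\rho_M$ of the right hand side of (4.2) is
$$\widehat c_1(\overline L)(\widehat\alpha\cap[M])+\mathrm a([\log\|s\|\,\alpha]).$$
By lemma 8.1 (2) this equals $\widehat\alpha\cap[D]$. Hence $\Delta_i(i^*E)=0$, and theorem 4.4 shows that $\Delta=0$. $\square$

**Corollary 8.4.** *Let $k$ be a number field, and let $\Sigma$ consist of all its embeddings into $\mathbb C$ and into the fields $\mathbb C_p$. Let $X$ be smooth and projective. Assume that, at all but finitely many places, the norms on $F$ and $T_X$ are induced by a model over a ring of $S$-integers. Then the Quillen norms make $\det R\Gamma(X,F)$ into an adelic line, and*
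$$\widehat{\deg}\,\det R\Gamma(X,F)=\widehat{\deg}\,f_*\big(\widehat{\operatorname{ch}}(\overline F)\widehat{\operatorname{Td}}(\overline T_X)\big).$$

*Proof.* The model is smooth at almost all places. By theorem 7.2, a generator of the determinant has Quillen norm one at almost all places. So the degree is defined, by the product formula. Now apply theorem 8.3 with $Y=\operatorname{Spec}k$. $\square$

**Remark 8.5.** No model is required at the places of bad reduction. If the Bismut-Köhler classes are used instead of $T^h$ at the archimedean places, the formulas acquire the usual term involving the $R$-genus, by the comparison in [6].
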